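\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Conformal shrinking of boundary components}
\author{Claude}
\date{Autonomous unpublished manuscript}

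\begin{abstract}
We prove that a boundary component of a plane domain is sent to a point by some conformal map of the domain if and only if it lies at infinite extremal distance from a disk in the domain. This characterizes the strong boundary components and completes a classification introduced by Sario in 1956. More generally, we give a necessary and sufficient condition for an arbitrary set of boundary components to be sent to points by a single conformal map. In particular, we characterize the domains that are conformally equivalent to the complement of a totally disconnected set. The proof collapses a neighborhood of the boundary onto a tree, and then constructs a conformal model of the domain in which the collapsing map is a Sobolev map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
In this paper we determine which boundary components of a plane domain can be turned into points by a conformal map. In a finitely connected domain, punctures correspond to punctures under every conformal map. In infinite connectivity, a point may correspond to a non-degenerate continuum. This phenomenon was studied by Gr\"otzsch \cite{Gr} and by Ahlfors and Beurling \cite{AB}, and it led Sario \cite{Sa} to divide boundary components into three types. The problem of recognizing the type was taken up by Jurchescu \cite{Ju}, Oikawa \cite{Oi}, Akaza and Oikawa \cite{AO}, and Ohtsuka \cite{Oh}; see \cite{SO} for an account. The same phenomenon is a basic difficulty in the theory of circle domains \cite{GM}, \cite{Sc}.

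Let $\Omega\subsetneq\Ch$ be a domain. Its boundary components correspond bijectively to the components of $\Ch\setminus\Omega$, which we call the \textit{ends} of $\Omega$. A conformal map $f\colon\Omega\to\Ch$, that is, an injective meromorphic function, induces a bijection $b\mapsto f(b)$ from the ends of $\Omega$ to those of $f(\Omega)$.

\begin{definition}[\cite{Sa}]
An end $b$ is \textit{weak} if $f(b)$ is a point for every conformal map $f$ of $\Omega$. It is \textit{strong} if $f(b)$ is a point for no such map. Otherwise it is \textit{unstable}.
\end{definition}

Fix a closed disk $B\subset\Omega$. Weak ends are well understood: $b$ is weak if and only if the closed curves in $\Omega$ separating $b$ from $B$ have extremal length zero \cite{Gr}, \cite{Ju}. For strong ends the relevant quantity is
\begin{align*}
\capa(b)=\inf_u\int_\Omega|\nabla u|^2,
\end{align*}
where $u$ ranges over the bounded continuous functions in $W^{1,2}_{\mathrm{loc}}(\Omega)$ that vanish on $B$ and equal $1$ near $b$. This is the reciprocal of the extremal distance from $B$ to $b$ in $\Omega$; see \cite{St}, \cite{Su}. It differs from Sario's capacity of a boundary component, which detects weakness. It is classical that an end with $\capa(b)>0$ is strong \cite{Oi}, \cite{SO}. As far as we know, the remaining part of Sario's problem has stayed open.

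\begin{question}\label{Q:Sario}
Which ends are strong? In particular, can every end with $\capa(b)=0$ be mapped to a point?
\end{question}

\begin{theorem}\label{T:Sario}
An end $b$ of a plane domain is strong if and only if $\capa(b)>0$.
\end{theorem}

The type of an end is therefore determined by two extremal lengths, that of the curves surrounding it and that of the curves approaching it. It also follows that strongness is local and quasiconformally invariant.

\begin{corollary}\label{C:qc}
Suppose that a quasiconformal homeomorphism takes a neighborhood in $\Omega$ of an end $b$ onto a neighborhood in $\Omega'$ of an end $b'$, carrying $b$ to $b'$. Then $b$ is strong if and only if $b'$ is strong.
\end{corollary}

A domain may have uncountably many non-degenerate ends, and a map that shrinks one of them may enlarge others. This leads to a more general problem.

\begin{question}\label{Q:all}
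Which sets of ends can be mapped to points by one conformal map? In particular, which domains are conformally equivalent to the complement of a totally disconnected compact set?
\end{question}

For a set $A$ of ends, define $\capa_A(b)$ in the same way as $\capa(b)$, but allow only those functions $u$ that \textit{have a limit at every end in $A$}. Our main result answers Question \ref{Q:all}, with no assumption on $\Omega$ or on $A$.

\begin{theorem}\label{T:main}
Let $A$ be a set of ends of a domain $\Omega\subsetneq\Ch$. There exists a conformal map $f$ of $\Omega$ such that $f(b)$ is a point for every $b\in A$ if and only if $\capa_A(b)=0$ for every $b\in A$.
\end{theorem}

Theorem \ref{T:Sario} is the case $A=\{b\}$. We record two other cases.

\begin{corollary}\label{C:Cantor}
A domain is conformally equivalent to the complement of a totally disconnected compact set if and only if every end has zero capacity with respect to the functions that are continuous on the end compactification.
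\end{corollary}

\begin{corollary}\label{C:countable}
Countably many ends, none of which is strong, can be mapped to points by a single conformal map.
\end{corollary}

For uncountable sets $A$, one cannot replace $\capa_A$ by $\capa$.

\begin{theorem}\label{T:example}
There exists a domain $\Omega$ without strong ends that has an end $b$ with the following property. If $f$ is a conformal map of $\Omega$ and $f(b)$ is a point, then $f(\Omega)$ has uncountably many non-degenerate ends.
\end{theorem}

It is natural to try to prove Theorem \ref{T:Sario} with a canonical map. The extremal problem defining $\capa(b)$ leads to the radial slit map, but under this map the image of $b$ may carry radial incisions \cite{OS}. One could also use circle domains, now that a proof of Koebe's conjecture has been announced \cite{OA1}. However, the end $b$ in Theorem \ref{T:example} is not strong, and yet it is a disk in every circle domain equivalent to $\Omega$. Our proofs use neither of these maps.

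\subsection{Sketch of the proof of Theorem \ref{T:main}}
Let $V$ be the closure, in the Dirichlet norm, of the functions that have limits at the ends in $A$. The capacity assumption is used only once, to find a conformal model of $\Omega$ whose complement has area zero and in which the coordinates $x$ and $y$ belong to $V$. In this model the identity can be approximated in energy by maps $g$ that have limits at the ends in $A$. These maps are neither injective nor holomorphic.

Since the complement is a null set, we can arrange that near the boundary $g$ factors through a \textit{tree}. The fibers of a map into a tree join points of the surrounding curves in pairs, without crossings. We use these pairs as a boundary condition in the Dirichlet principle. The result is a conformal map $f$, still with coordinates in $V$, such that $g\circ f^{-1}$ is a Sobolev map of the whole plane.

The $\bar\partial$-derivative of $g\circ f^{-1}$ is small in $L^2$, so this map is close to the identity in energy. It is also constant on the continuum $f(b)$ for each $b\in A$. Hence all these continua are small. Because the coordinates of $f$ lie in $V$, the step can be repeated in smaller and smaller regions, and the limit map sends all the ends in $A$ to points.

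Several ingredients have precedents. The duality in Section \ref{S:duality} is the method of orthogonal projection \cite[Chapter V]{AS}. Covering a small planar set by Lipschitz stripes and collapsing them is a technique of Matou\v sek \cite{Ma} and of Alberti, Cs\"ornyei and Preiss \cite{ACP}. Collapsing regions onto trees, and restoring injectivity afterwards by a change of conformal model, appears in the work of Ntalampekos \cite{Nt1} on the Sierpi\'nski gasket. Capacities whose competitors are continuous across a set on which no energy is counted are studied in \cite{Nt2}. Finally, the recent papers \cite{OA2} and \cite{HL} on removability require functions to remain Sobolev in a second coordinate system, and \cite{HL} eliminates non-degenerate boundary continua by iteration. In those papers a homeomorphism across the boundary is given at the outset, whereas we are given only a capacity condition.

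\subsection{Organization of the paper}
Section \ref{S:prelim} contains notation and the construction of conformal maps from spaces of Dirichlet functions. In Section \ref{S:trees} we associate such a space to a map into a tree; only Proposition \ref{P:tree} and Corollary \ref{C:stable} are needed later. The first conformal model is constructed in Section \ref{S:model}. In Section \ref{S:shrinking} we carry out the shrinking and prove Theorem \ref{T:main} and its corollaries. Theorem \ref{T:example} is proved in Section \ref{S:example}.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation}
We assume that $\infty\in\Omega$, so $E=\Ch\setminus\Omega$ is a compact subset of $\C$. A conformal map is \textit{normalized} if $f(z)=z+O(1/z)$ at $\infty$. A statement holds \textit{near} $E$, or near an end, if it holds in the intersection of $\Omega$ with a neighborhood of that set. We denote by $\eta$ a function in $C_c^\infty(\C)$ that equals $1$ on a neighborhood of $E$.

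Lebesgue measure in dimension one or two is denoted by $|\cdot|$. The $L^2$ norm of a $1$-form or of a derivative matrix is denoted by $\|\cdot\|$, where matrices carry the Hilbert--Schmidt norm. We abbreviate ``piecewise linear'' to PL.

An \textit{exhaustion} is a sequence of compact sets $E_n\subset\C$ with $E_{n+1}\subset\inter E_n$ and $\bigcap_nE_n=E$, such that each $E_n$ is a finite union of disjoint closed polygonal Jordan regions. These regions are the \textit{holes} of \textit{level} $n$. Exhaustions exist, and $E_1$ may be chosen inside any given neighborhood of $E$. Two holes are either disjoint or nested. For each hole $H$, the sets $H\cap\Omega$ and $\inter H\cap\Omega$ are connected. We fix $\chi_H\in C_c^\infty(\inter H)$ with $0\le\chi_H\le1$ and $\chi_H=1$ on a neighborhood of $E\cap H$.

The holes containing an end $b$ decrease to $b$. If $f$ is a normalized conformal map, then the closed regions bounded by the corresponding curves $f(\partial H)$ decrease to $f(b)$. Therefore
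\begin{align}\label{E:diam}
\diam f(\partial H)\searrow\diam f(b)\quad\text{as }H\searrow b.
\end{align}

\subsection{Dirichlet functions and capacity}
Let $\D$ be the space of real functions $u\in W^{1,2}_{\mathrm{loc}}(\Omega)$ with $\|du\|<\infty$. It is a Hilbert space with squared norm $\|du\|^2+\int_Bu^2$, where the last integral is taken with respect to spherical area. By the Poincar\'e inequality, convergence in $\D$ implies convergence in $W^{1,2}_{\mathrm{loc}}(\Omega)$. Let $\D_0$ be the closure of the smooth functions whose differential has compact support in $\Omega$. It contains the constants and every function of $\D$ that vanishes near $E$.

Given a set $A$ of ends, let $C_A$ be the space of bounded continuous functions in $\D$ that have a limit at every $b\in A$. Let $V=V_A$ be the closure of $C_A$ in $\D$. Then $\D_0\subset V$. We use two standard facts.

\begin{enumerate}[(D1)]
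\item\label{D1} The following operations are continuous on $\D$: the maximum and minimum of two functions; multiplication by $\eta$ or $\chi_H$; and $(a_1,a_2)\mapsto\Psi(a_1,a_2)$, where $\Psi\in C^1(\R^2)$ has bounded gradient. They preserve $C_A$, and hence $V$.
\item\label{D2} The functions of $C_A$ that are locally PL on $E_1\cap\Omega$ are dense in $V$.
\end{enumerate}
For the second fact one mollifies, using a partition of unity, and then interpolates on a fine locally finite triangulation with angles bounded below. The pointwise errors can be made to tend to zero at $E$, so limits at ends are unchanged.

\begin{lemma}\label{L:peak}
Suppose that $\capa_A(b)=0$ and let $H$ be a hole containing $b$. There exist $w_k\in C_A$ with $0\le w_k\le1$, vanishing outside $\inter H$ and equal to $1$ near $b$, such that $w_k\to0$ in $\D$. Moreover, $w_ku\to0$ in $\D$ for every bounded $u\in\D$.
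\end{lemma}

\begin{proof}
Take a minimizing sequence for $\capa_A(b)$, truncate it to $[0,1]$, and multiply by $\chi_H$. For the last claim write $d(w_ku)=u\,dw_k+w_k\,du$. Since $w_k\to0$ locally in measure, the second term tends to zero by dominated convergence.
\end{proof}

We call the $w_k$ \textit{peak functions}. The lemma shows that the vanishing of $\capa_A(b)$ does not depend on $B$.

\subsection{Duality and conformal maps}\label{S:duality}
For $W\subset\D$ define
\begin{align*}
W^*=\Big\{a\in\D:\int_\Omega da\wedge d\psi=0\ \text{ for all }\psi\in W\Big\}.
\end{align*}
This is a closed subspace, and it contains $\D_0$ by Stokes' theorem.

\begin{lemma}\label{L:dual}
If $Z$ is a closed subspace of $\D$ containing $\D_0$, then $Z^{**}=Z$.
\end{lemma}

\begin{proof}
Clearly $Z\subset Z^{**}$. If $u\notin Z$, then orthogonal projection gives $p\in\D$ such that $dp$ is orthogonal to $dZ$ but not to $du$. Since $\D_0\subset Z$, the function $p$ is harmonic. Testing against a function that passes from $0$ to $1$ across a smooth Jordan curve in $\Omega$ shows that $*dp$ has zero period on that curve. Hence $*dp=dv$ for some $v\in\D$. Then $v\in Z^*$ and $\int du\wedge dv\ne0$, so $u\notin Z^{**}$.
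\end{proof}

\begin{definition}
A closed subspace $Z$ with $\D_0\subset Z\subset\D$ is \textit{stable} if $\Psi(a_1,a_2)\in Z$ whenever $a_1,a_2\in Z$ and $\Psi\in C^1(\R^2)$ has bounded gradient. A normalized conformal map $f$ of $\Omega$ is \textit{$Z$-admissible} if $\C\setminus f(\Omega)$ has area zero and $\eta\re f,\eta\im f\in Z$.
\end{definition}

The choice of $\eta$ is irrelevant, since $\D_0\subset Z$. The space $V$ is stable by \ref{D1}, and intersections of stable spaces are stable.

\begin{lemma}\label{L:dipole}
Let $Z$ be stable. There exists a holomorphic function $f=u+iv$ on $\Omega\setminus\{\infty\}$ with $f(z)=z+O(1/z)$ at $\infty$, such that $\eta u\in Z$ and $\eta v\in Z^*$. If also $\eta v\in Z$, then $f$ is a $Z$-admissible conformal map.
\end{lemma}

\begin{proof}
Put $x_0=(1-\eta)x$ and $y_0=(1-\eta)y$. The form $\alpha=dx_0+*dy_0$ vanishes near $E$ and near $\infty$. Choose $p\in Z$ such that $\alpha+dp$ is orthogonal to $dZ$, and let $u=x_0+p$. If $\varphi\in Z$ vanishes near $\infty$, then $\int d\varphi\wedge dy_0=0$ by Stokes' theorem, so $du$ is orthogonal to $d\varphi$. As in Lemma \ref{L:dual}, it follows that $u$ is harmonic on $\Omega\setminus\{\infty\}$ and has a single-valued conjugate $v$. Thus
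\begin{align}\label{E:Euler}
\int_\Omega d\varphi\wedge dv=0\quad\text{for all }\varphi\in Z\text{ that vanish near }\infty.
\end{align}
Near $\infty$ the harmonic function $u-x=p$ has finite energy. After adding a constant we therefore have $f(z)=z+O(1/z)$. The function $\eta u$ agrees with $p$ near $E$, so it lies in $Z$. Every function in $Z$ is the sum of a function in $\D_0$ and a function in $Z$ supported in the interior of $\{\eta=1\}$. Hence \eqref{E:Euler} gives $\eta v\in Z^*$.

Suppose that $\eta v\in Z$, and let $\Psi\in C_c^\infty(\C)$. The function $\Psi\circ f$ vanishes near $\infty$ and agrees with $\Psi(\eta u,\eta v)$ near $E$, so it lies in $Z$. Let $\nu(\zeta)$ be the number of preimages of $\zeta$ under $f$. By \eqref{E:Euler},
\begin{align*}
0=\int_\Omega(\partial_x\Psi)(f)\,|f'|^2=\int_\C\nu\,\partial_x\Psi.
\end{align*}
For large $R$, the map $f$ sends $\{|z|>R\}$ injectively onto the complement of a bounded set, and $|f'|^2$ is integrable over the rest of $\Omega$. Thus $\nu-1\in L^1(\C)$. Its distributional $x$-derivative vanishes, so $\nu=1$ a.e. Since $f$ is open, it is injective, and its image has full measure.
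\end{proof}

\begin{lemma}\label{L:Sobolev}
Let $Z$ be stable and let $f$ be $Z$-admissible.
\begin{enumerate}[\upshape(i)]
\item If $h\in W^{1,2}(\C)$ has compact support, then $h\circ f\in Z$.
\item If $g\in W^{1,2}_{\mathrm{loc}}(\Omega\setminus\{\infty\})$ and $\eta g\in Z^*$, then $g\circ f^{-1}\in W^{1,2}_{\mathrm{loc}}(\C)$.
\item $Z^*\subset Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have just seen (i) for smooth $h$. The general case follows by approximation and the conformal invariance of energy.

For (ii), extend the form $d(g\circ f^{-1})$ by zero to a form $\beta\in L^2_{\mathrm{loc}}(\C)$. For $\Psi\in C_c^\infty(\C)$ we have
\begin{align*}
\int_\C d\Psi\wedge\beta=\int_\Omega d(\Psi\circ f)\wedge d(\eta g)+\int_\Omega d(\Psi\circ f)\wedge d((1-\eta)g).
\end{align*}
The first term vanishes by (i) and the second by Stokes' theorem. Hence $\beta=dh$ for some $h\in W^{1,2}_{\mathrm{loc}}(\C)$. On the connected set $f(\Omega)\cap\C$, the functions $h$ and $g\circ f^{-1}$ differ by a constant.

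Finally, by (ii) every $g\in Z^*$ agrees near $E$ with a function $h\circ f$ as in (i). This proves (iii).
\end{proof}

\section{Maps into trees}\label{S:trees}

In this section $A$ is any set of ends, and no capacity assumption is made. Fix an exhaustion. A \textit{tree map} is a locally PL map $\tau\colon E_1\cap\Omega\to T$, where $T\subset\R^2$ is a finite polygonal tree, such that $\|D\tau\|<\infty$ and $\tau$ has a limit at every end in $A$.

\begin{prop}\label{P:tree}
For every tree map $\tau$ there exists a linear subspace $W\subset C_A$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $W$ contains every function of $C_A$ that agrees near $E$ with $\theta\circ\tau$ for some Lipschitz function $\theta\colon T\to\R$.
\item $W\subset W^*$.
\item $W^*$ is stable.
\end{enumerate}
\end{prop}

\begin{corollary}\label{C:stable}
The space $V^*$ is stable.
\end{corollary}

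\begin{proof}
A function $w\in C_A$ that is locally PL on $E_1\cap\Omega$ is a tree map into a segment. The corresponding space $W_w$ satisfies $w\in W_w\subset V$. By \ref{D2}, $V^*$ is the intersection of the stable spaces $W_w^*$.
\end{proof}

\subsection{Chords}
For $m\ge2$ choose a PL map $\tau_m\colon E_1\to T$ that equals $\tau$ on $E_1\setminus\inter E_m$ and sends each hole $H$ of level $m$ into $\tau(\partial H)$. This is possible because $\tau(\partial H)$ is a subtree, and hence contractible. Then
\begin{align}\label{E:range}
\tau_m(H)\subset\tau(H\cap\Omega)\quad\text{for every hole $H$ of level at most $m$.}
\end{align}
Triangulate $E_1$ and subdivide $T$ so that $\tau_m$ is simplicial and $E_1,\dots,E_m$ are subcomplexes.

Let $n<m$, and let $t$ be an interior point of an edge $e$ of $T$. The fiber $\tau_m^{-1}(t)$ meets each triangle that is mapped onto $e$ in a segment joining two of its sides. Hence $\tau_m^{-1}(t)\cap E_n$ is a compact $1$-manifold with boundary $\tau^{-1}(t)\cap\partial E_n$. We call its arc components the \textit{chords} over $t$.

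Parametrize $e$ by arclength. As $t$ runs through the interior of $e$, the chords form finitely many parallel families $\gamma_t$, which we call \textit{bands}. A band is a quadrilateral with two opposite sides on the boundary of a hole. We may thus label the endpoints of $\gamma_t$ as $p(t)$ and $q(t)$, so that $p(t)$ moves along $\partial E_n$ in the positive direction and $q(t)$ in the negative direction. For $a\in L^1(\partial E_n)$ put
\begin{align*}
N_{n,m}(a)=\sum_{\text{bands}}\int|a(p(t))-a(q(t))|\,dt.
\end{align*}
This is a seminorm. If $L_n$ is the Lipschitz constant of $\tau$ along $\partial E_n$, then
\begin{align}\label{E:equi}
N_{n,m}(a)\le L_n\int_{\partial E_n}|a|\,ds.
\end{align}
The spaces $L^1(\partial E_n)$ are separable. By \eqref{E:equi} and a diagonal argument, there is a sequence of indices $m$ along which
\begin{align*}
N_n(a)=\lim_mN_{n,m}(a)
\end{align*}
exists for all $n$ and $a$. From now on $m$ is restricted to this sequence. We apply $N_n$ to functions of $\D$ by taking traces.

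Call a function $\psi$ on $E_k$ \textit{$C$-compatible} with $\tau_m$ if it is constant on every connected subset of $E_k$ on which $\tau_m$ is constant, and its increment along any segment in $E_k$ is at most $C$ times the length of the image path under $\tau_m$. Let $k\le n<m$. Such a function is constant on the chords and on the edges of $\partial E_n$ that are mapped to vertices. Therefore $N_{n,m}(\psi)=0$, and
\begin{align}\label{E:bands}
\int_{\partial E_n}a\,d\psi=\sum_{\text{bands}}\int\big(a(p(t))-a(q(t))\big)\frac{d}{dt}\psi(\gamma_t)\,dt,\qquad\Big|\frac{d}{dt}\psi(\gamma_t)\Big|\le C.
\end{align}

\begin{lemma}\label{L:limit}
Suppose that $\psi_m$ is $C$-compatible with $\tau_m$ on $E_k$, and that $\psi_m\to\psi$ locally uniformly on $E_k\cap\Omega$ along a subsequence. Then for all $n\ge k$ and $a\in L^1(\partial E_n)$ we have $\int_{\partial E_n}a\,d\psi_m\to\int_{\partial E_n}a\,d\psi$ along this subsequence, and
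\begin{align}\label{E:W}
N_n(\psi)=0,\qquad\Big|\int_{\partial E_n}a\,d\psi\Big|\le CN_n(a).
\end{align}
\end{lemma}

\begin{proof}
On $\partial E_n$ the functions $\psi_m$ converge uniformly and their derivatives are bounded by $CL_n$. Hence the derivatives converge weak-$*$ in $L^\infty$. This gives the convergence of the integrals, and the inequality follows from \eqref{E:bands}. Moreover, $N_{n,m}(\psi)=N_{n,m}(\psi-\psi_m)\to0$ by \eqref{E:equi}.
\end{proof}

\subsection{Proof of Proposition \ref{P:tree}}
Let $W$ be the set of $\psi\in C_A$ that are locally Lipschitz near $E$ and satisfy \eqref{E:W} for some constant $C$, for all large $n$ and all $a\in L^1(\partial E_n)$. This is a linear space. Lemma \ref{L:limit}, applied to $\psi_m=\theta\circ\tau_m$, proves (i). We claim that
\begin{align}\label{E:Wstar}
W^*=\{a\in\D:N_n(a)\to0\text{ as }n\to\infty\}.
\end{align}
The claim gives (ii) at once. It also gives (iii), because
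\begin{align*}
N_n(\Psi(a_1,a_2))\le\sup|\nabla\Psi|\,\big(N_n(a_1)+N_n(a_2)\big).
\end{align*}

If $a,\psi\in\D$ and $\psi$ is Lipschitz in a neighborhood of $\partial E_n$, then
\begin{align}\label{E:Stokes}
\int_{\Omega\setminus E_n}da\wedge d\psi=-\int_{\partial E_n}a\,d\psi.
\end{align}
Together with \eqref{E:W}, this shows that $N_n(a)\to0$ implies $a\in W^*$.

Conversely, let $a\in W^*$. Fix $n$ and a Borel representative of $a$ on $\partial E_n$, and let $m>n$. A chord $\gamma=\gamma_t$ divides its hole into two sides. If $a(p(t))\ge a(q(t))$, let $S_\gamma$ be the side containing the chords $\gamma_s$, $s>t$, of the same band. Otherwise let $S_\gamma$ be the other side. For $z\in E_n$ define
\begin{align*}
\psi_m(z)=\int_T\#\{\text{chords $\gamma$ over $t$}:z\in S_\gamma\}\,dt.
\end{align*}
For a.e.\ $t$ the number of chords over $t$ is at most the number $K$ of linear pieces of $\tau$ on $\partial E_n$, which does not depend on $m$. Hence the functions $\psi_m$ are uniformly bounded. Across each band, the derivative of $\psi_m(\gamma_t)$ is a.e.\ equal to $1$ where $a(p(t))\ge a(q(t))$, and to $-1$ elsewhere.

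If $Y\subset E_n$ is connected, then the indicator function of $S_\gamma$ is constant on $Y$ unless $\gamma$ meets $Y$. Therefore, for connected compact sets $Y\subset E_n$,
\begin{align}\label{E:osc}
\osc_Y\psi_m\le\int_T\#\{\text{chords $\gamma$ over $t$}:\gamma\cap Y\ne\emptyset\}\,dt.
\end{align}
Taking for $Y$ a component of a fiber, or a segment, and recalling that distinct chords are disjoint, we see that $\psi_m$ is $1$-compatible with $\tau_m$ on $E_n$. By \eqref{E:bands},
\begin{align}\label{E:attained}
\int_{\partial E_n}a\,d\psi_m=N_{n,m}(a).
\end{align}

By the Arzel\`a--Ascoli theorem, a subsequence of $\psi_m$ converges locally uniformly on $E_n\cap\Omega$ to a bounded locally Lipschitz function $\psi$ with $|\nabla\psi|\le|D\tau|$ a.e. If $H\subset E_n$ is a hole, then \eqref{E:range} and \eqref{E:osc} give
\begin{align*}
\osc_{H\cap\Omega}\psi\le K\cdot\operatorname{length}\big(\tau(H\cap\Omega)\big).
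\end{align*}
As $H$ decreases to an end in $A$, the diameter of $\tau(H\cap\Omega)$ tends to zero. So does its length, since $T$ is a finite tree. Hence $\psi$ has a limit at every end in $A$.

Extend $\psi$ to $\Omega\setminus E_n$ as a Lipschitz function vanishing near $\infty$. Then $\psi\in C_A$, and $\psi\in W$ by Lemma \ref{L:limit}. Since $a\in W^*$, we obtain from \eqref{E:attained} and \eqref{E:Stokes} that
\begin{align*}
N_n(a)=\int_{\partial E_n}a\,d\psi=\int_{E_n\cap\Omega}da\wedge d\psi\le\int_{E_n\cap\Omega}|\nabla a|\,|D\tau|.
\end{align*}
The last integral tends to zero as $n\to\infty$. This proves \eqref{E:Wstar}. \qed

\section{The first conformal model}\label{S:model}

From now on \textit{admissible} means $V$-admissible. A normalized conformal map $F$ identifies the spaces $\D$, $C_A$, $V$ of $\Omega$ with the corresponding spaces of $F(\Omega)$. Under this identification, $F$ is admissible if and only if the identity map of $F(\Omega)$ is admissible.

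\begin{prop}\label{P:model}
If $\capa_A(b)=0$ for every $b\in A$, then there exists an admissible map of $\Omega$.
\end{prop}

\begin{proof}
Let $f=u+iv$ be given by Lemma \ref{L:dipole} with $Z=V$. It suffices to show that $v$ has a finite limit at every $b\in A$. Indeed, the truncations of $\eta v$ then lie in $C_A$ and converge to $\eta v$, so $\eta v\in V$.

Fix $b\in A$ and a hole $H\supset b$ on which $\eta=1$, and put $U=\inter H\cap\Omega$. Let $w$ be a peak function for $b$ in $H$. Take $\varphi,\beta\in C_c^\infty(\R)$ with $\varphi(0)=0$, and let $\tilde\beta$ be a primitive of $\beta$. We have $\varphi(w)\arctan(\eta u)\in V$ by \ref{D1}, and $\tilde\beta(\eta v)\in V^*$ by Corollary \ref{C:stable}. The first function vanishes outside $U$. Hence
\begin{align*}
\int_U\varphi(w)\beta(v)\frac{|f'|^2}{1+u^2}=-\int_U\varphi'(w)\beta(v)\arctan(u)\,dw\wedge dv.
\end{align*}
In other words, the identity
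\begin{align}\label{E:theta}
\int_U\Big(\int_0^w\theta(t,v)\,dt\Big)\frac{|f'|^2}{1+u^2}=-\int_U\theta(w,v)\arctan(u)\,dw\wedge dv
\end{align}
holds for $\theta(t,s)=\varphi'(t)\beta(s)$. Each side is the integral of $\theta$ against a finite signed measure on $[0,1]\times\R$, and these products determine such measures. Thus \eqref{E:theta} holds for every bounded Borel function $\theta$.

Up to a null set, $U$ is a countable union of compact sets on which the Sobolev map $(w,v)$ is Lipschitz. Let $S\subset[0,1]\times\R$ be the image of this union. It is a Borel set, and by the area formula
\begin{align*}
|S|\le\int_U|dw\wedge dv|\le\|dw\|\,\|d(\eta v)\|.
\end{align*}
Let $\theta$ be the indicator function of the complement of $S$. The right side of \eqref{E:theta} vanishes, so $\int_0^w\theta(t,v)\,dt=0$ a.e.\ in $U$.

Choose a hole $H'\supset b$ such that $w=1$ on $U'=\inter H'\cap\Omega$. Then at almost every point of $U'$ the value of $v$ lies in
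\begin{align*}
Y=\{s\in\R:(t,s)\in S\text{ for a.e. }t\in[0,1]\},
\end{align*}
and $|Y|\le|S|$. Since $v$ is a submersion off a countable set, almost every point of $v(U')$ belongs to $Y$. The set $v(U')$ is an interval, because $U'$ is connected. Therefore
\begin{align*}
\osc_{U'}v\le\|dw\|\,\|d(\eta v)\|.
\end{align*}
By Lemma \ref{L:peak} the right side can be made arbitrarily small, so $v$ has a finite limit at $b$.
\end{proof}

\section{Shrinking the ends}\label{S:shrinking}

\subsection{Collapsing a null set onto a tree}
The next lemma is a version of the stripe construction in \cite{Ma} and \cite{ACP}. We denote the identity matrix by $I$.

\begin{lemma}\label{L:stripes}
Suppose that $|E|=0$ and let $\varepsilon>0$. There exists a Lipschitz map $g_0\colon\C\to\C$, equal to the identity outside a bounded set, such that $\|Dg_0-I\|<\varepsilon$ and such that, on a polygonal neighborhood of $E$, the map $g_0$ is PL and takes values in a finite union of segments.
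\end{lemma}

\begin{proof}
Consider the $N$ closed squares of a grid of mesh $h$ that meet $E$. Their union is a neighborhood of $E$, and $\delta=h\sqrt N\to0$ as $h\to0$. For a $1$-Lipschitz PL function $\varphi\colon\R\to\R$, the \textit{horizontal collapse} onto the graph $x=\varphi(y)$ is
\begin{align*}
(x,y)\mapsto\big(\med\{x-h,\varphi(y),x+h\},\,y\big),
\end{align*}
where $\med$ denotes the median. It maps the stripe $|x-\varphi(y)|\le h$ into the graph, and it is $1$-Lipschitz for the maximum norm. \textit{Vertical collapses} are defined symmetrically.

We apply collapses successively. At each stage, the image of a square lies within distance $h/2$, in the maximum norm, of the image of its center. Thus, if we collapse onto a graph through the current image of the center, then the whole square is mapped into that graph. We then call the square \textit{finished}. Its later images lie in finite unions of segments.

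As long as the current centers of at least $\sqrt N$ unfinished squares lie on a $1$-Lipschitz graph $x=\varphi(y)$, we collapse onto a PL such graph. This happens at most $\sqrt N$ times. Then we partially order the unfinished squares by their current centers, setting $(x,y)\preceq(x',y')$ if $|x'-x|\le y'-y$, and ordering squares with equal centers linearly. A chain lies on a $1$-Lipschitz graph $x=\varphi(y)$, so it has fewer than $\sqrt N$ elements. Group the squares according to the length of the longest chain that ends at them. This gives fewer than $\sqrt N$ antichains.

The centers in an antichain lie on a $1$-Lipschitz graph $y=\varphi(x)$. Vertical collapses preserve this property, since they fix the first coordinate and are $1$-Lipschitz for the maximum norm. Hence one vertical collapse for each antichain finishes all the squares.

Let $\Phi=(\Phi_1,\Phi_2)$ be the composition of all these collapses. Then $|\Phi_1-x|\le\delta$ and $|\nabla\Phi_1|\le1$. For $Q=[-R,R]^2$ it follows that
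\begin{align*}
\int_Q|\nabla(\Phi_1-x)|^2\le2\int_Q(1-\partial_x\Phi_1)\le8R\delta.
\end{align*}
The same estimates hold for $\Phi_2-y$. For small $h$, the map $g_0=\mathrm{id}+\eta(\Phi-\mathrm{id})$ has the required properties.
\end{proof}

\begin{lemma}\label{L:collapse}
Suppose that the identity map of $\Omega$ is admissible and let $\varepsilon>0$. There exist an exhaustion, a tree map $\tau\colon E_1\cap\Omega\to T$, a PL map $\pi\colon T\to\C$, and a locally Lipschitz map $g\colon\Omega\setminus\{\infty\}\to\C$ such that
\begin{align*}
g=\mathrm{id}\text{ near }\infty,\qquad g=\pi\circ\tau\text{ near }E,\qquad\|Dg-I\|<\varepsilon.
\end{align*}
\end{lemma}

\begin{proof}
Take $g_0$ from Lemma \ref{L:stripes}, and an exhaustion with $E_1$ inside the polygonal neighborhood given there. On each hole of level $1$, the map $g_0$ takes values in a finite graph. It lifts to the universal cover of this graph, and the image of the lift is a finite tree. Place disjoint PL copies of these trees in one finite polygonal tree $T\subset\R^2$. We obtain PL maps $\tau_0\colon E_1\to T$ and $\pi\colon T\to\C$ with $g_0=\pi\circ\tau_0$ on $E_1$.

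Extend $\tau_0$ to a compactly supported Lipschitz map $\C\to\R^2$. Its coordinates lie in $V$ by Lemma \ref{L:Sobolev}(i). By \ref{D2} there are maps $\sigma_k\colon\Omega\to\R^2$, locally PL on $E_1\cap\Omega$ and with coordinates in $C_A$, such that $\sigma_k\to\tau_0$ in $\D$.

Since $T$ is a compact contractible polyhedron, there is a PL retraction $\rho\colon\R^2\to T$ with finitely many affine pieces. A continuous function on $\R^2$ with finitely many affine pieces is a finite maximum of finite minima of affine functions \cite{Ov}. By \ref{D1} we conclude that $\pi\circ\rho\circ\sigma_k\to\pi\circ\rho\circ\tau_0$ in $\D$. The limit equals $g_0$ on $E_1\cap\Omega$.

Let $\chi$ be the sum of the functions $\chi_H$ over the holes of level $1$. For large $k$, the tree map $\tau=\rho\circ\sigma_k$ and the map $g=(1-\chi)g_0+\chi\cdot(\pi\circ\tau)$ are as required.
\end{proof}

\subsection{From the collapsing map to a conformal map}

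\begin{prop}\label{P:shrink}
Suppose that the identity map of $\Omega$ is admissible. Let $X\subset\Omega$ be compact and let $\delta>0$. There exists an admissible map $f$ such that $|f(z)-z|<\delta$ on $X$ and $\diam f(b)<\delta$ for every $b\in A$.
\end{prop}

\begin{proof}
Let $\varepsilon>0$, take $\tau$ and $g$ from Lemma \ref{L:collapse}, and let $W$ be the space that Proposition \ref{P:tree} associates to $\tau$. Then $\eta\re g$ and $\eta\im g$ belong to $W$.

\smallskip
\textbf{Step 1: the conformal map.} The space $Z=V\cap W^*$ is stable. Let $M$ be the closure of $V^*+W$. By Lemma \ref{L:dual} we have $M^*=V^{**}\cap W^*=Z$, and hence $Z^*=M$. Now $V^*\subset V$ by Lemma \ref{L:Sobolev}(iii), and $V^*\subset W^*$ because $W\subset V$. Also $W\subset V\cap W^*$. Therefore
\begin{align*}
W\subset Z^*\subset Z\subset V.
\end{align*}
Lemma \ref{L:dipole} gives a $Z$-admissible map $f$, which is in particular admissible.

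\smallskip
\textbf{Step 2: comparison with $g$.} By Lemma \ref{L:Sobolev}(ii), the map $k=g\circ f^{-1}-\mathrm{id}$ lies in $W^{1,2}_{\mathrm{loc}}(\C)$. Near $\infty$ it is holomorphic and $O(1/z)$. Integration by parts gives $\|\partial k\|=\|\bar\partial k\|$, these being the $L^2$ norms of the Wirtinger derivatives. We have $|Dk|^2=2(|\partial k|^2+|\bar\partial k|^2)$, and $f(\Omega)$ has full measure. By conformal invariance,
\begin{align}\label{E:k}
\|Dk\|^2=4\|\bar\partial k\|^2=4\|\bar\partial g\|^2\le2\|Dg-I\|^2\le2\varepsilon^2.
\end{align}
Since $k\circ f=g-f$, we also have $\|Df-I\|\le\|Dk\|+\|Dg-I\|\le3\varepsilon$. The function $f(z)-z$ is holomorphic on $\Omega$ and vanishes at $\infty$. Hence $|f(z)-z|\le C\varepsilon$ on $X$, where $C$ depends only on $X$ and $\Omega$.

\smallskip
\textbf{Step 3: the size of the ends.} Let $b\in A$ and suppose that $d=\diam f(b)>0$. Choose Cartesian coordinates $(x,y)$ in which the continuum $f(b)$ lies in $R=[0,d]\times[-d,d]$ and projects onto $[0,d]$. Let $k_1$ be the component of $k$ in the $x$-direction. Since $g$ has a limit at $b$, there is a constant $c$ such that $k_1$ has the limit $c-x$, from within $f(\Omega)$, at every point $(x,y)\in f(b)$.

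For a.e.\ $x\in[0,d]$, almost every point of the segment $\{x\}\times[-d,d]$ lies in $f(\Omega)$, and $k_1$ has an absolutely continuous representative on this segment. The segment meets $f(b)$, so this representative takes the value $c-x$. Let $\mu(x)$ be the mean of $k_1$ over the segment and let $J(x)=\int_{-d}^d|Dk(x,y)|\,dy$. Then, for a.e.\ $x,x'\in[0,d]$,
\begin{align*}
|\mu(x)-(c-x)|\le J(x),\qquad|\mu(x)-\mu(x')|\le\frac1{2d}\int_R|Dk|.
\end{align*}
It follows that
\begin{align*}
\frac d2\le J(x)+J(x+d/2)+\frac1{2d}\int_R|Dk|\quad\text{for a.e. }x\in[0,d/2].
\end{align*}
Integrating in $x$, and using the Cauchy--Schwarz inequality and \eqref{E:k}, we get
\begin{align*}
\frac{d^2}4\le\frac54\int_R|Dk|\le\frac52\,d\varepsilon.
\end{align*}
Thus $\diam f(b)\le10\varepsilon$ for every $b\in A$. It remains to take $\varepsilon$ small.
\end{proof}

We need to perform this step inside one hole, while changing the map only slightly elsewhere.

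\begin{lemma}\label{L:local}
Let $F$ be an admissible map of $\Omega$, let $H$ be a hole that meets $E$, and let $\delta>0$. There exists an admissible map $G$ such that $|G-F|<\delta$ on $\Omega\setminus\inter H$ and $\diam G(b)<\delta$ for every $b\in A$ contained in $H$.
\end{lemma}

\begin{proof}
We replace $\Omega$ by $F(\Omega)$, and $H$ by the closed region bounded by $F(\partial H)$, so that $F$ is the identity. We choose a cutoff function $\chi_H$ for this region as before. The ends of the domain $\Omega'=\Ch\setminus(E\cap H)$ are the ends of $\Omega$ contained in $H$. Let $A'$ consist of those that belong to $A$. Multiplication by $\chi_H$, followed by extension by zero, maps $V_A(\Omega)$ into $V_{A'}(\Omega')$, and also maps $V_{A'}(\Omega')$ into $V_A(\Omega)$. In particular, the identity map of $\Omega'$ is admissible.

Apply Proposition \ref{P:shrink} to $\Omega'$ with $X=\Ch\setminus\inter H$, and let $G$ be the restriction of the resulting map $f$ to $\Omega$. The complement of $G(\Omega)$ is the union of the null sets $\C\setminus f(\Omega')$ and $f(E\setminus H)$. The coordinates of $\chi_Hf$ lie in $V_A(\Omega)$. Those of $\eta(1-\chi_H)f$ extend to functions in $C_c^\infty(\C)$, so they lie in $V_A(\Omega)$ by Lemma \ref{L:Sobolev}(i). The sum of these two maps equals $G$ near $E$. Hence $G$ is admissible.
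\end{proof}

\subsection{Finishing the proof of Theorem \ref{T:main}}
Suppose first that a conformal map $f$ sends every end in $A$ to a point, and let $b\in A$. There are Lipschitz functions $\lambda$ on the sphere, of arbitrarily small energy, that equal $1$ near the point $f(b)$ and vanish on $f(B)$. The functions $\lambda\circ f$ lie in $C_A$, so $\capa_A(b)=0$.

Conversely, suppose that $\capa_A(b)=0$ for all $b\in A$, and let $F_0$ be the admissible map given by Proposition \ref{P:model}. Fix an exhaustion in which $E_1$ is a single hole and every hole meets $E$. List all the holes as $H_1,H_2,\dots$ in order of non-decreasing level. Thus, if $l>j$, then $H_l$ is either disjoint from $H_j$ or contained in $\inter H_j$.

We define admissible maps $F_j$ inductively, and declare some of the holes \textit{active}. The hole $H_1$ is active. For $j>1$, let $i(j)$ be the largest index $i<j$ such that $H_i$ is active and contains $H_j$. The hole $H_j$ is active if
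\begin{align}\label{E:active}
\diam F_{j-1}(\partial H_j)<3\cdot2^{-i(j)}.
\end{align}
If $H_j$ is active, then $F_j$ is obtained by applying Lemma \ref{L:local} to $F_{j-1}$ and $H_j$ with $\delta=2^{-j}$. Otherwise $F_j=F_{j-1}$. In both cases
\begin{align}\label{E:steps}
|F_j-F_{j-1}|<2^{-j}\quad\text{on }\Omega\setminus\inter H_j.
\end{align}
A compact subset of $\Omega$ meets only finitely many holes. Hence $F_j$ converges locally uniformly, and by Hurwitz's theorem the limit $f$ is a normalized conformal map.

We claim that every $b\in A$ lies in infinitely many active holes. Suppose that $H_i$ is the last one. Then $\diam F_i(b)<2^{-i}$, so by \eqref{E:diam} there is $j>i$ with $b\subset H_j$ and $\diam F_i(\partial H_j)<2^{-i}$. An active hole $H_l$ with $i<l<j$ does not contain $b$, so it is disjoint from $H_j$. Therefore $i(j)=i$, and \eqref{E:steps} gives $|F_{j-1}-F_i|<2^{-i}$ on $\partial H_j$. Thus \eqref{E:active} holds and $H_j$ is active, a contradiction.

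Let $H_j$, $j>1$, be an active hole containing $b$. The curve $\partial H_j$ is disjoint from $\inter H_l$ for every $l\ge j$. By \eqref{E:steps} we have $|f-F_{j-1}|\le2^{1-j}\le2^{-i(j)}$ on $\partial H_j$, and so
\begin{align*}
\diam f(b)\le\diam f(\partial H_j)\le5\cdot2^{-i(j)}.
\end{align*}
Here $i(j)$ is the index of the preceding active hole containing $b$, which tends to infinity by the claim. Hence $f(b)$ is a point. \qed

\medskip

Theorem \ref{T:Sario} follows because $\capa_{\{b\}}(b)=\capa(b)$. Corollary \ref{C:Cantor} is the case in which $A$ is the set of all ends.

\begin{proof}[Proof of Corollary \ref{C:qc}]
Suppose that $\capa(b)=0$. Transport peak functions supported in a small hole around $b$ by the quasiconformal map, and extend them by zero. Their energies change by a bounded factor, so $\capa(b')=0$. By symmetry and Theorem \ref{T:Sario}, the corollary follows.
\end{proof}

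\begin{proof}[Proof of Corollary \ref{C:countable}]
Let $A=\{b_1,b_2,\dots\}$, where $\capa(b_j)=0$ for all $j$. Fix $b\in A$ and $\varepsilon>0$. Take a competitor $u$ for $\capa(b)$ with $\|du\|<\varepsilon$, and mark a hole containing $b$ on which $u=1$.

We modify $u$ successively. If $b_j$ lies in a marked hole, we do nothing. Otherwise, take a hole containing $b_j$, of level at least $j$ and disjoint from the marked holes. By Lemma \ref{L:peak}, applied with the empty set of ends, there is a peak function $w$ for $b_j$ in this hole with $\|d(wu)\|<2^{-j}\varepsilon$. Replace $u$ by $(1-w)u$, and mark a hole containing $b_j$ on which $w=1$.

These changes are locally finite in $\Omega$ and never affect a hole that is already marked. The resulting function is a competitor for $\capa(b)$ that is constant near every $b_j$, and its energy is at most $4\varepsilon^2$. Hence $\capa_A(b)=0$, and Theorem \ref{T:main} applies.
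\end{proof}

\section{Ends that cannot be shrunk simultaneously}\label{S:example}

In this section we prove Theorem \ref{T:example}. Outside the unit disk we write $z=e^{s+i\theta}$, with $s>0$ and $\theta\in\mathbb T=\R/2\pi\mathbb Z$. The Dirichlet integral has its Euclidean form in the coordinates $(s,\theta)$. We take $B=\{|z|\ge e\}\cup\{\infty\}$.

\subsection{The domain}
For $k\in\N$ let $J_k=[4^{-k},2\cdot4^{-k}]$, and let $C_k\subset\mathbb T$ be a Cantor set with $|\mathbb T\setminus C_k|\le8^{-k}$. In each component of $\mathbb T\setminus C_k$ choose a sequence of disjoint closed arcs that accumulates at both endpoints of the component and nowhere else. For fixed $k$, list all these arcs as $I_{k,j}$, $j\in\N$. Choose Cantor sets $P_{k,j}\subset I_{k,j}$ of positive measure, and Cantor sets $Q_{k,j}\subset J_k$ with
\begin{align}\label{E:barrier}
|J_k\setminus Q_{k,j}|\le2^{-j}|P_{k,j}|.
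\end{align}
Let $b$ be the closed unit disk and put
\begin{align*}
E=b\cup\bigcup_k(J_k\times C_k)\cup\bigcup_{k,j}(Q_{k,j}\times P_{k,j}).
\end{align*}
This set is compact. For each $k$ the set $C_k\cup\bigcup_jP_{k,j}$ is closed and nowhere dense. Hence every point of $(J_k\times\mathbb T)\setminus E$ can be joined by a short circular arc to a radial segment crossing this annulus, without meeting $E$. It follows that $\Omega=\Ch\setminus E$ is a domain. Its ends are the disk $b$, the segments $J_k\times\{\theta\}$ with $\theta\in C_k$, and points.

\subsection{No end is strong}
By Theorem \ref{T:Sario} it suffices to show that the disk and the segments have capacity zero. Consider the function of $s$ that equals $1$ to the left of $J_k$, equals $0$ to the right of $J_k$, and is linear on $J_k$. Its energy in $\Omega$ is at most $|\mathbb T\setminus C_k|/|J_k|\le2^{-k}$. Thus $\capa(b)=0$.

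Let $\sigma=J_k\times\{\theta_0\}$ with $\theta_0\in C_k$, and let $\varepsilon>0$. Choose $\delta>0$ and a Lipschitz function $w_1$, with values in $[0,1]$ and energy less than $\varepsilon$, that vanishes on $B$ and equals $1$ within distance $2\delta$ of the two endpoints of $\sigma$. Each of the intervals $(\theta_0-\delta,\theta_0)$ and $(\theta_0,\theta_0+\delta)$ contains infinitely many of the chosen arcs. Pick $I_{k,j}$ in the first and $I_{k,l}$ in the second, with $2^{-j}+2^{-l}<\varepsilon$.

Let $\varphi(\theta)$ be the Lipschitz function that vanishes outside $(\theta_0-\delta,\theta_0+\delta)$ and has derivative $1/|P_{k,j}|$ on $P_{k,j}$, derivative $-1/|P_{k,l}|$ on $P_{k,l}$, and derivative zero elsewhere. Define $w=\max\{w_1,\varphi\}$ on $J_k\times\mathbb T$, and $w=w_1$ elsewhere. Then $w$ is Lipschitz and equals $1$ near $\sigma$. By \eqref{E:barrier}, its energy in $\Omega$ is at most
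\begin{align*}
\varepsilon+\frac{|J_k\setminus Q_{k,j}|}{|P_{k,j}|}+\frac{|J_k\setminus Q_{k,l}|}{|P_{k,l}|}<2\varepsilon.
\end{align*}
Hence $\capa(\sigma)=0$.

\subsection{The obstruction}
Let $A$ be a set of ends that contains all but countably many of the segments, and let $u$ be a competitor for $\capa_A(b)$. The set $C=\bigcap_kC_k$ has measure at least $2\pi-1/7>6$. For $\theta\in C$, the ray $(0,1]\times\{\theta\}$ meets $E$ exactly in the segments $J_k\times\{\theta\}$. For all but countably many such $\theta$, these segments all belong to $A$, so $u$ has the same limit at the two endpoints of each of them.

Along such a ray, $u$ equals $1$ for small $s$ and vanishes at $s=1$, and only finitely many segments lie in between. Thus, for a.e.\ $\theta\in C$, the integral of $|\partial_su|$ over the part of the ray in $\Omega$ is at least $1$. The Cauchy--Schwarz inequality and Fubini's theorem give $\|du\|^2\ge|C|>6$. Therefore $\capa_A(b)>0$.

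By Theorem \ref{T:main}, no conformal map of $\Omega$ sends $b$ and all but countably many of the segments to points. This proves Theorem \ref{T:example}. \qed

\end{document}
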